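\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\D}{\mathcal{D}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\title{Lower large deviations for the maximum of the characteristic polynomial of the circular $\beta$-ensemble}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The logarithm of the characteristic polynomial of the circular $\beta$-ensemble with $N$ points resembles a branching random walk with $\log N$ generations, and its maximum is close to $\sqrt{2/\beta}\log N$. We find the lower large deviations of this maximum for every $\beta>0$. For $x\in(0,1)$, it stays below $x\sqrt{2/\beta}\log N$ with probability $\exp(-\Theta(N^{1-x}(\log N)^{-3/4}))$. The bounds are uniform in the level up to a bounded distance from the typical value, where they give a doubly exponential left tail. They also hold for the eigenvalue counting function. We show that the conditioning forces the polynomial to be flat on large scales. The main tool is a comparison with branching Brownian motion, which we derive from the loop equation.
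\end{abstract}

\section{Introduction}
This paper is about the probability that the characteristic polynomial of a random unitary matrix is unusually small on the whole unit circle. Fix $\beta>0$. The circular $\beta$-ensemble consists of $N$ random angles $\omega_1,\dots,\omega_N\in\R/2\pi\mathbb Z$ with density proportional to $\prod_{j<k}|e^{i\omega_j}-e^{i\omega_k}|^\beta$. For $\beta=2$ these are the eigenangles of a Haar unitary matrix. Put
\[
X_N(z)=\prod_{j=1}^N(1-ze^{-i\omega_j}),\qquad \log X_N(z)=\sum_{j=1}^N\log(1-ze^{-i\omega_j}),
\]
with the principal branch of the logarithm. For a fixed $\sigma\in\{1,i,-i\}$ we consider
\begin{equation}
M_N=\sup_{|z|=1,\ X_N(z)\neq0}\Re\bigl(\sigma\log X_N(z)\bigr).
\end{equation}
If $\sigma=1$, this is the maximum of $\log|X_N|$. If $\sigma=\pm i$, then $M_N/\pi$ is the largest one-sided fluctuation of the eigenvalue counting function, centred to have average zero over the circle. The typical value of $M_N$ is
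\begin{equation}
m_N=\sqrt{2/\beta}\,\Bigl(\log N-\frac34\log\log N\Bigr).
\end{equation}
For $\beta=2$ this was predicted by Fyodorov, Hiary and Keating \cite{FHK}, together with the limit law. Arguin, Belius and Bourgade \cite{ABB} confirmed the first term and Paquette and Zeitouni \cite{PZ18} the second. For all $\beta$, Chhaibi, Madaule and Najnudel \cite{CMN} proved that $M_N-m_N$ is tight, and Paquette and Zeitouni \cite{PZ25} proved convergence in law. Lambert, Najnudel, Paquette and Zeitouni \cite{LNPZ} recently identified the limit as a shifted sum of two independent Gumbel variables. This line of work is guided by an approximate branching random walk hidden in $\log X_N$.

We ask how small $\P(M_N\le t)$ is for $t$ below $m_N$. Theorem~\ref{thm_main} gives the logarithm of this probability up to constant factors, and Theorem~\ref{thm_flat} describes how the event is realised. We do not know of an earlier result that gives even the power of $N$ when $t=xm_N$ with $x\in(0,1)$.

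On trees the question has been answered. Gantert and H\"ofelsauer \cite{GH} found the large deviation rates for the maximum of a branching random walk. They showed that upper deviations cost as much as for independent walks, whereas lower deviations feel the dependence. See Derrida and Shi \cite{DS17} for continuous time, Chen and He \cite{CH} for the case of at least two children, and \cite{FHL} for finer results on the binary tree. For the planar Gaussian free field, Ding \cite{D} proved doubly exponential bounds on the left tail of the maximum, with non-matching exponents. Related bounds for the multiplicative chaos of Gaussian fields with average zero are in \cite{LRV,BOW}. For very large values of $|X_N|$ we refer to \cite{FGH}.

To bound the probability from above, we move a circle from the inside of the disc towards the boundary. Along the way we follow a Laplace functional built from the law of the maximum of branching Brownian motion, and we show that it is monotone. This is in the spirit of Kahane's interpolation \cite{K}, of Polchinski's equation \cite{Po} and of its analogue on trees \cite{DSp}. As the field is not Gaussian, we integrate by parts with the loop equation, and we control the errors by a weighted form of an argument of Bourgade, Mody and Pain \cite{BMP}. For the bound from below we combine a first moment estimate with a barrier, as in \cite{B,CMN}, with a smooth transport of the points, as in \cite{J,L}. We apply the transport in both directions, a device familiar from the Mermin--Wagner theorem \cite{Pf}. No earlier result on $M_N$ is used.

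Throughout, $c$ and $C$ are positive constants that depend only on $\beta$ and may change from line to line. We write $a\asymp b$ if $cb\le a\le Cb$, and $N$ is always sufficiently large. For a function $f$ of an angle, $\av f=\frac1{2\pi}\int_{-\pi}^{\pi} f(\theta)\,d\theta$ and $\|f\|^2=\av{|f|^2}$. For a function $H$ of the points, $\partial_jH=\partial H/\partial\omega_j$ and $|\nabla H|^2=\sum_j|\partial_jH|^2$. We work with the normalised field
\[
\phi(z)=\sqrt\beta\,\Re\bigl(\sigma\log X_N(z)\bigr).
\]
It is harmonic in the open disc and vanishes at $0$, and $\phi\le\sqrt\beta M_N$ by the maximum principle.

Section~2 defines the speed function and recalls facts on branching Brownian motion. The results are in Section~3. Section~4 contains auxiliary lemmas and Section~5 the proofs.

\section{Speed function and branching Brownian motion}

\subsection{The speed function}
For $t\ge1$ and $v\ge0$ let
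\begin{equation}
\kappa_N(t)=N\,t^{-3/4}e^{-t\sqrt{\beta/2}},\qquad \mu(v)=\sqrt2\,v-\frac3{2\sqrt2}\log(1+v).
\end{equation}
The function $\mu$ is increasing, and inverting it shows that
\begin{equation}\label{eq_invert}
\mu(n)=\sqrt\beta\,t+O(1)\quad\text{implies}\quad Ne^{-n}\asymp\kappa_N(t).
\end{equation}
In terms of the distance $y\in[0,m_N-1]$ from the typical value,
\begin{equation}\label{eq_kappa}
\kappa_N(m_N-y)=\Bigl(\frac{\log N}{m_N-y}\Bigr)^{3/4}e^{y\sqrt{\beta/2}}\ge c\,e^{y\sqrt{\beta/2}}.
\end{equation}

\subsection{The maximum of branching Brownian motion}
Let $R_v$ be the maximum at time $v$ of a standard branching Brownian motion with binary branching at rate one.

\begin{theorem}[Bramson \cite{B}]\label{thm_bramson}
There is $C_0>0$ such that $\P(R_v\ge\mu(v)-C_0)\ge\frac12$ for all $v\ge1$.
\end{theorem}

The function $q(v,x)=\P(x+R_v\ge0)$ is non-decreasing in $x$. By \cite{McK} it solves
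\begin{equation}\label{eq_kpp}
\partial_vq=\tfrac12\partial_x^2q+q-q^2,\qquad q(0,x)=\mathbf 1_{\{x\ge0\}}.
\end{equation}
For a Brownian motion $B$, the Feynman--Kac formula gives
\begin{equation}\label{eq_fk}
q(v,x)=e^v\,\E\Bigl[\exp\Bigl(-\int_0^vq(v-s,x+B_s)\,ds\Bigr)\mathbf 1_{\{x+B_v\ge0\}}\Bigr].
\end{equation}
In particular, $q(v,\cdot)$ has Gaussian decay at $-\infty$.

\section{Results}

\begin{theorem}\label{thm_main}
Let $\beta>0$ and $\sigma\in\{1,i,-i\}$. There are $c,C>0$ such that the following holds for all $N\ge C$.
\begin{itemize}
\item[(a)] If $1\le t\le m_N-C$, then $\P(M_N\le t)\le\exp(-c\,\kappa_N(t))$.
\item[(b)] If $C\log\log N\le t\le m_N-C$, then $\P(M_N\le t)\ge\exp(-C\kappa_N(t))$.
\end{itemize}
\end{theorem}

Here is the picture behind the speed. Cut the circle into $K\asymp\kappa_N(t)$ arcs. On each arc, the oscillations of $\phi$ on scales below $1/K$ resemble a branching Brownian motion run for time $\log(N/K)$. By \eqref{eq_invert}, their maximum is $\sqrt\beta\,t+O(1)$. Suppressing the first $K$ Fourier modes of $\phi$ costs a constant per mode, and keeping the remaining oscillations in check costs a constant per arc. The next theorem shows that the suppression really takes place.

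\begin{theorem}\label{thm_flat}
Let $t$ be as in Theorem~\ref{thm_main}(b). For $0\le r\le1-C/\kappa_N(t)$ and $y\ge C$,
\[
\P\Bigl(\frac1{2\pi}\int_{-\pi}^\pi|\phi(re^{i\theta})|\,d\theta>y\Bigm|M_N\le t\Bigr)\le\exp\bigl(-c\,y\,\kappa_N(t)\bigr).
\]
\end{theorem}

Without conditioning, the variance of $\phi$ at the largest of these radii is of order $\log\kappa_N(t)$.

\begin{corollary}\label{cor}
\begin{itemize}
\item[(a)] For every $x\in(0,1)$, with constants that also depend on $x$,
\[
-\log\P\bigl(M_N\le x\sqrt{2/\beta}\log N\bigr)\asymp N^{1-x}(\log N)^{-3/4}.
\]
\item[(b)] We have $\P(M_N\le m_N-y)\le\exp(-c\,e^{y\sqrt{\beta/2}})$ for all $y\ge C$. For $C\le y\le m_N/2$, this probability is at least $\exp(-Ce^{y\sqrt{\beta/2}})$.
\item[(c)] We have $\E[e^{c|M_N-m_N|}]\le C$. Hence the convergence in law of $M_N-m_N$ from \cite{PZ25} holds with convergence of all moments.
\end{itemize}
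\end{corollary}

\begin{remark}
Part (a) of the corollary separates the polynomial from both models with which it is usually compared. For $N$ independent centred Gaussian variables of variance $\beta^{-1}\log N$, the cost of the same event is of order $N^{1-x^2}(\log N)^{-1/2}$, which is much larger. For a branching random walk with $\log N$ generations it is much smaller. It is of order $\log N$ in the setting of \cite{GH}, and of order $(\log N)^2$ for binary branching with Gaussian steps \cite{CH}. On a tree, the first few particles can move down and take all their descendants with them. This strategy is not available to $\phi$, whose average over every circle is zero.

We do not prove that $-\log\P(M_N\le t)/\kappa_N(t)$ converges. For $t<C\log\log N$ we only obtain the bound in Theorem~\ref{thm_main}(a).
\end{remark}

\section{Preliminaries}

\subsection{The loop equation}
For $|z|<1$ define
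\[
a_j=a_j(z)=\frac z{e^{i\omega_j}-z},\qquad s=s(z)=\sum_{j=1}^Na_j(z),\qquad \D_z=-i\sum_{j=1}^Na_j(z)\,\partial_j.
\]
Differentiation gives
\begin{equation}\label{eq_der}
\partial_j\log X_N=ia_j,\quad z(\log X_N)'=-s,\quad \partial_ja_j=-ia_j(1+a_j),\quad zs'=\sum_ja_j(1+a_j).
\end{equation}
The following identity is standard.

\begin{lemma}\label{lem_loop}
For every smooth complex function $F$ of $(\omega_1,\dots,\omega_N)$,
\[
\E\Bigl[\Bigl(\frac\beta2s(N+s)+\Bigl(1-\frac\beta2\Bigr)zs'\Bigr)F\Bigr]=\E[\D_zF].
\]
\end{lemma}

\begin{proof}
The density $\varrho$ of the ensemble is absolutely continuous in each variable, and $\partial_j\log\varrho=\frac\beta2\sum_{k\ne j}\cot\frac{\omega_j-\omega_k}2$. Since $(a_j-a_k)\cot\frac{\omega_j-\omega_k}2=-i(a_j+a_k+2a_ja_k)$, symmetrising in $j$ and $k$ gives
\[
\sum_ja_j\,\partial_j\log\varrho=-\frac{i\beta}2\bigl(s(N+s)-zs'\bigr).
\]
Insert this and $\sum_j\partial_ja_j=-izs'$ into $\sum_j\int\partial_j(a_jF\varrho)=0$.
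\end{proof}

We parametrise circles by $u\ge1$ and set
\[
r_u=(1-e^{-u})^{1/2},\qquad b=e^u-1=\frac{r_u^2}{1-r_u^2},\qquad \phi_u(\theta)=\phi(r_ue^{i\theta}).
\]
Once $u$ is fixed, we put $z=r_ue^{i\theta}$ and regard $a_j$ and $s$ as functions of $\theta$. Then $b\asymp e^u$, $|a_j|\le Cb$ and $|1+a_j|\le C|a_j|$. By \eqref{eq_der},
\begin{equation}\label{eq_der2}
\partial_u\phi_u=-\frac{\sqrt\beta}{2b}\Re(\sigma s),\qquad |\partial_\theta\phi_u|\le\sqrt\beta\,|s|,\qquad \partial_j\phi_u=-\sqrt\beta\,\Im(\sigma a_j).
\end{equation}
The next lemma holds for every configuration of points. Its second part takes the place of independence between distant arcs.

\begin{lemma}\label{lem_sieve}
\begin{itemize}
\item[(a)] $\sum_j|a_j|^2=b(N+2\Re s)\le2b|N+s|$ and $|N+s|\ge\max(N/2,|s|)$.
\item[(b)] For every square integrable complex function $f$ of $\theta$,
\[
\mathcal S(f):=\sum_j|\av{fa_j}|^2\le N\|f\|^2+2\|f\|\,\|fs\|.
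\]
\end{itemize}
\end{lemma}

\begin{proof}
For $z,z'$ in the open disc we have
\[
\sum_ja_j(z)\overline{a_j(z')}=\frac{z\bar z'}{1-z\bar z'}\bigl(N+s(z)+\overline{s(z')}\bigr),
\]
as can be checked for each $j$ separately. The choice $z'=z$ gives the identity in (a). It shows that $N+2\Re s\ge0$, which implies the inequalities in (a). For (b), expand the fraction as a geometric series. With $e_k(\theta)=e^{ik\theta}$ this gives
\[
\mathcal S(f)=\sum_{k\ge1}r_u^{2k}\Bigl(N|\av{fe_k}|^2+2\Re\bigl(\av{fse_k}\overline{\av{fe_k}}\bigr)\Bigr).
\]
Now use the inequalities of Cauchy--Schwarz and Bessel.
\end{proof}

\subsection{An inequality for the F-KPP equation}
Let $\psi(y)=1/\cosh(9y)$ and note that $\int\psi<1$. Convolutions act on the variable $x$.

\begin{lemma}\label{lem_kpp}
There is an absolute constant $C_2\geq1$ such that for all $v>0$ and $x\in\R$,
\[
(q^2*\psi)(v,x)\le C_2\bigl(q(v,x-2)^2+e^{-v}(q*\psi)(v,x)\bigr).
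\]
\end{lemma}

\begin{proof}
For $v\le1$ it is enough to use $q^2\le q$. Let $v\ge1$ and write \eqref{eq_fk} as $q(v,x)=e^v\E[G(B)]$, where $0\le G\le1$. Let $k>0$. The path $s\mapsto x+B_s-ks/v$ lies above $x-k+B_s$ and has the same endpoint. Monotonicity of $q$ and the Cameron--Martin formula therefore give
\[
q(v,x-k)\ge e^v\,\E\bigl[G(B)\,e^{-kB_v/v-k^2/(2v)}\bigr].
\]
Letting $k\downarrow0$, we get
\[
\partial_xq\le\frac{e^v}v\E[G(B)B_v]\le3q+\frac{e^v}v\E[B_v;B_v>3v]\le3q+e^{-v}.
\]
Thus $\partial_xq\le4q$ wherever $q\ge e^{-v}$.

Drop $v$ from the notation, and let $x_1$ be the smallest point of $[x-2,\infty)$ with $q(x_1)\ge e^{-v}$. For $x'\ge x_1$ we have $q(x')\le q(x_1)e^{4(x'-x_1)}$ and $\psi(x-x')\le C\psi(x-x_1)e^{-9(x'-x_1)}$. Hence
\begin{equation}\label{eq_tailint}
\int_{x_1}^\infty q(x')^p\,\psi(x-x')\,dx'\le Cq(x_1)^p\,\psi(x-x_1),\qquad p=1,2.
\end{equation}
Integration over $[x_1,x_1+1]$ shows that $(q*\psi)(x)\ge c\,q(x_1)\psi(x-x_1)$. As $q\le q(x_1)$ to the left of $x_1$, it follows that $(q^2*\psi)(x)\le Cq(x_1)(q*\psi)(x)$. If $q(x_1)=e^{-v}$, we are done. Otherwise $x_1=x-2$, and \eqref{eq_tailint} with $p=1$ gives $(q*\psi)(x)\le Cq(x-2)$.
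\end{proof}

\subsection{A ballot estimate}

\begin{lemma}\label{lem_ballot}
Let $\xi_1,\dots,\xi_m$ be independent and centred, with variances in $[\frac12,2]$ and $\E[e^{|\xi_i|}]\le C'$. Let $S_i=\xi_1+\dots+\xi_i$. For $y\ge0$ and $x\in\R$, both
\[
\P\bigl(S_i\ge-y-2\log(1+i)\text{ for all }i\le m\bigr)\quad\text{and}\quad\P(S_m\in[x,x+y])
\]
are at most $C(1+y)m^{-1/2}$, where $C$ depends only on $C'$.
\end{lemma}

\begin{proof}
The second bound follows from the Berry--Esseen theorem. For the first, let $\tau$ be the first time at which the constraint fails. The variable $\Xi=\max_i(|\xi_i|-2\log(1+i))_+$ has bounded mean, and
\[
(S_{\tau\wedge m})_-\le y+4\log(1+\tau\wedge m)+\Xi.
\]
Both $(S_m)_+$ and $\mathbf 1_{\{\tau>m\}}$ are non-decreasing in the steps. By Harris' inequality and optional stopping,
\[
c\sqrt m\,\P(\tau>m)\le\E[(S_m)_+;\tau>m]\le\E[(S_{\tau\wedge m})_-]\le C+y+4\,\E[\log(1+\tau\wedge m)].
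\]
The same argument at time $i\le m$ shows that $\P(\tau>i)\le C(y+\log(1+i))/\sqrt i$. Therefore $\E[\log(1+\tau\wedge m)]\le\sum_{i<m}\P(\tau>i)/(i+1)\le C(1+y)$, and the claim follows.
\end{proof}

\subsection{Verblunsky coefficients}
Given $\alpha_0,\dots,\alpha_{N-1}$, let $\Phi_0=\Phi_0^*=1$ and
\[
\Phi_{k+1}=z\Phi_k-\bar\alpha_k\Phi_k^*,\qquad\Phi_{k+1}^*=\Phi_k^*-\alpha_kz\Phi_k.
\]
Suppose that $|\alpha_k|<1$ for $k\le N-2$ and $|\alpha_{N-1}|=1$. For $k\le N-1$ we then have $\Phi_k^*(z)=\prod_{l=1}^k(1-\zeta_lz)$ with $|\zeta_l|<1$, and $|\Phi_k|=|\Phi_k^*|$ on the unit circle. The $N$ zeros of $\Phi_N^*$ lie on the unit circle.

\begin{theorem}[Killip and Nenciu \cite{KN}; for this form see \cite{KS,CMN}]\label{thm_kn}
Let the $\alpha_k$ be independent with rotation invariant laws. Let $|\alpha_k|^2$ have law $\mathrm{Beta}(1,\beta(k+1)/2)$ for $k\le N-2$, and let $|\alpha_{N-1}|=1$. Then $\Phi_N^*$ has the law of $X_N$.
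\end{theorem}

Let $\alpha$ be rotation invariant, with $|\alpha|^2$ of law $\mathrm{Beta}(1,\beta l/2)$. As $l\to\infty$, uniformly for complex $|\lambda|\le4$,
\begin{equation}\label{eq_mgf}
\log\E\exp\bigl(\lambda\sqrt\beta\,\Re(\sigma\log(1-\alpha))\bigr)=\frac{\lambda^2}{2l}+O(l^{-2}).
\end{equation}
Indeed, with $p=\lambda\sqrt\beta\sigma/2$ and $p'=\lambda\sqrt\beta\bar\sigma/2$, the expectation equals $\sum_{m\ge0}\binom pm\binom{p'}m\E|\alpha|^{2m}$. The term $m=1$ is $\lambda^2/(2l)+O(l^{-2})$. The binomial coefficients grow polynomially in $m$, so the later terms add up to at most $C\,\E[|\alpha|^4(1-|\alpha|^2)^{-C}]=O(l^{-2})$.

\section{Proofs}

\subsection{The upper bound}
We begin with an approximate Gaussian integration by parts formula that remains valid after a change of measure. For a smooth real function $H$ of the points, write
\[
\E_H[\,\cdot\,]=\frac{\E[\,\cdot\;e^H]}{\E[e^H]},\qquad\mathcal E=\frac1N\E_H|\nabla H|^2.
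\]

\begin{lemma}\label{lem_ibp}
Let $1\le u\le\log N$. Let $g,w\colon\R\to\R$ be smooth, with
\[
0\le g\le1,\qquad|g'|\le9g,\qquad|w'|+|w''|+|w'''|\le C_*g.
\]
Evaluate these functions at $\phi_u(\theta)$ and put $\mathcal G=\E_H\av{g^2+\frac{e^u}Ng}$. Then, with $C$ depending only on $\beta$ and $C_*$,
\begin{align}
\bigl|\E_H\av{w'\,\partial_u\phi_u-\tfrac12w''}\bigr|&\le C\bigl(\mathcal G+e^{-2u}\mathcal E\bigr),\label{eq_ibp}\\
\frac1N\E_H\bigl|\nabla(e^u\av w)\bigr|^2&\le Ce^{2u}\mathcal G+\frac18\mathcal E.\label{eq_grad}
\end{align}
\end{lemma}

\begin{proof}
Let $F$ depend smoothly on $\theta$ and on the points. Apply Lemma~\ref{lem_loop} to $Fe^H$ and average over $\theta$. Since $\av{F\D_zH}=-i\sum_j\av{Fa_j}\partial_jH$, we obtain
\begin{equation}\label{eq_tilted}
\Bigl|\E_H\Bigl\langle\Bigl(\frac\beta2s(N+s)+\Bigl(1-\frac\beta2\Bigr)zs'\Bigr)F-\D_zF\Bigr\rangle\Bigr|\le\E_H\bigl[\mathcal S(F)^{1/2}|\nabla H|\bigr].
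\end{equation}

\textbf{1. Step}: a weighted local law. We claim that
\begin{equation}\label{eq_local}
\E_H\av{g|s|^2}\le C\bigl(b^2\,\E_H\av g+\mathcal E\bigr).
\end{equation}
Take $F=g\bar s/(N+s)$, so that the first term in \eqref{eq_tilted} is $\frac\beta2g|s|^2$. By \eqref{eq_der} and Lemma~\ref{lem_sieve}(a),
\[
|zs'|+|\D_z\phi(z)|\le Cb|N+s|,\qquad|\D_zs(z)|+|\D_z\overline{s(z)}|\le Cb^2|N+s|.
\]
As $|s|\le|N+s|$, this gives $|zs'F|+|\D_zF|\le Cg(b|s|+b^2)$. Moreover $|F|\le2g|s|/N$ and $|Fs|\le g|s|$, so Lemma~\ref{lem_sieve}(b) and $g\le1$ give $\mathcal S(F)\le C\av{g|s|^2}/N$. Consequently
\[
\E_H\av{g|s|^2}\le C\,\E_H\av{g(b|s|+b^2)}+C\bigl(\E_H\av{g|s|^2}\bigr)^{1/2}\mathcal E^{1/2}.
\]
All these quantities are finite, and \eqref{eq_local} follows from Young's inequality.

\textbf{2. Step}: proof of \eqref{eq_grad}. For $\varepsilon\in(0,1]$, Lemma~\ref{lem_sieve}(b) gives
\[
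\frac1N\mathcal S(w')\le C\varepsilon^{-1}\|g\|^2+C\varepsilon N^{-2}\|gs\|^2.
\]
With \eqref{eq_local} and $b\le e^u\le N$, we get
\begin{equation}\label{eq_S}
\frac1N\E_H\mathcal S(w')\le C\varepsilon^{-1}\mathcal G+C\varepsilon e^{-2u}\mathcal E.
\end{equation}
By \eqref{eq_der2} we have $|\nabla\av w|^2\le\beta\mathcal S(w')$. A small enough $\varepsilon$ therefore yields \eqref{eq_grad}.

\textbf{3. Step}: proof of \eqref{eq_ibp}. Take $F=\sigma w'$. By \eqref{eq_der} and Lemma~\ref{lem_sieve}(a),
\[
\D_zF=\frac{\sqrt\beta}2w''\Bigl(\sigma^2\sum_ja_j^2-\sum_j|a_j|^2\Bigr)=\frac{\sqrt\beta}2w''\bigl(\sigma^2(zs'-s)-b(N+2\Re s)\bigr).
\]
Since $zs'=-i\partial_\theta s$, integration by parts in $\theta$ and \eqref{eq_der2} show that
\[
|\av{w'zs'}|+|\av{w''zs'}|\le C\av{g|s|^2}.
\]
Hence \eqref{eq_tilted} becomes
\[
\Bigl|\E_H\Bigl\langle\frac\beta2N\sigma s\,w'+\frac{\sqrt\beta}2bNw''\Bigr\rangle\Bigr|\le C\,\E_H\av{g(|s|^2+b|s|)}+\E_H\bigl[\mathcal S(w')^{1/2}|\nabla H|\bigr].
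\]
Take the real part and divide by $\sqrt\beta\,bN$. By \eqref{eq_der2}, the left hand side turns into that of \eqref{eq_ibp}. By \eqref{eq_local}, the right hand side is then at most
\[
C\Bigl(\frac bN\E_H\av g+\frac{\mathcal E}{bN}+\frac1N\E_H\mathcal S(w')+\frac{\mathcal E}{b^2}\Bigr).
\]
We conclude with \eqref{eq_S} for $\varepsilon=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}(a)]
\textbf{1. Step}: the test function. Fix a smooth non-decreasing $\chi$ that equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. For $\delta,C_3>0$ with $\delta e^{C_3}\le\frac14$, define
\[
\eta(v)=\delta\bigl(e^{C_3(1-e^{-v})}-1\bigr),\qquad g=\delta\,q*\psi,\qquad w=\delta\,q*\chi-\eta(v)\,g.
\]
Primes on $g$ and $w$ denote derivatives in $x$. The first three derivatives of $\chi$ and $\psi$ are bounded by a multiple of $\psi$, and $0\le\eta\le\frac14$. So $g(v,\cdot)$ and $w(v,\cdot)$ satisfy the hypotheses of Lemma~\ref{lem_ibp} with an absolute constant $C_*$. Also,
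\begin{equation}\label{eq_w0}
w(0,x)=0\quad\text{for }x\le0.
\end{equation}

We claim that for any $C_1\ge1$ we can choose $\delta$ and $C_3$ so that
\begin{equation}\label{eq_sub}
w+\tfrac12w''-\partial_vw\ge C_1g^2+\delta e^{-v}g\qquad\text{for all }v>0,\ x\in\R.
\end{equation}
By \eqref{eq_kpp}, the left hand side equals $\delta\,q^2*\chi-\eta\delta\,q^2*\psi+\eta'g$, where $\eta'=C_3e^{-v}(\eta+\delta)$. We have $g^2\le\delta^2q^2*\psi$ by Cauchy--Schwarz, and $(q^2*\chi)(v,x)\ge q(v,x-2)^2$ by monotonicity. Lemma~\ref{lem_kpp} thus gives
\[
C_1g^2+\eta\delta\,q^2*\psi\le C_1C_2(\eta+\delta)\bigl(\delta\,q^2*\chi+e^{-v}g\bigr).
\]
So \eqref{eq_sub} holds if $C_3=C_1C_2+1$ and $C_1C_2\delta e^{C_3}\le\frac14$. The value of $C_1$ is fixed in the next step.

\textbf{2. Step}: the differential inequality. Let $\bar t=\sqrt\beta\,t$ and define $n\ge1$ by $\mu(n)=\bar t+2+C_0$. Put
\[
U=\log(\delta N/C_1),\qquad u_0=U-n.
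\]
By \eqref{eq_invert}, $e^{u_0}\asymp\kappa_N(t)$. By \eqref{eq_kappa}, $u_0\ge1$ if $t\le m_N-C$ with $C$ large. For $u\in[u_0,U]$, evaluate $w$ and $g$ at $(U-u,\phi_u(\theta)-\bar t)$, and let
\[
Z_u=e^u\av w,\qquad H=\iota Z_{u_0}-Z_u,\qquad\Gamma_\iota(u)=\E[e^H],
\]
where $\iota\in\{0,1\}$. The case $\iota=1$ will be needed for Theorem~\ref{thm_flat}.

Apply \eqref{eq_grad} with this $H$ on the two circles $u$ and $u_0$. On the second one we just use $\mathcal G\le2$. We get $\mathcal E\le Ce^{2u}\mathcal G+C\iota e^{2u_0}+\frac12\mathcal E$, where $\mathcal G$ refers to the circle $u$. Together with \eqref{eq_ibp}, this yields
\[
\E_H\av{w'\,\partial_u\phi_u}\ge\E_H\Bigl\langle\frac12w''-C_1g^2-C_1\frac{e^u}Ng\Bigr\rangle-C_1\iota\,e^{2u_0-2u}.
\]
Here $C_1\ge1$ depends only on $\beta$, because $C_*$ does not depend on $\delta$ or $C_3$. This is the constant that we use in the first step. With $v=U-u$ we have $C_1e^u/N=\delta e^{-v}$. So by \eqref{eq_sub}, for $u_0<u<U$,
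\[
\frac d{du}\log\Gamma_\iota(u)=-e^u\,\E_H\av{w-\partial_vw+w'\,\partial_u\phi_u}\le C_1\iota\,e^{2u_0-u}.
\]
On $\{M_N\le t\}$ we have $\phi_U\le\bar t$, and hence $Z_U=0$ by \eqref{eq_w0}. Integrating from $u_0$ to $U$, we obtain
\begin{equation}\label{eq_two}
\P(M_N\le t)\le\E[e^{-Z_{u_0}}],\qquad\E[e^{Z_{u_0}};M_N\le t]\le\exp(C_1e^{u_0}).
\end{equation}

\textbf{3. Step}: the inner circle. By Theorem~\ref{thm_bramson}, $q(n,-\bar t-2)\ge\frac12$. Restricting the convolution to $y\in[1,x+2]$ gives $(q*\chi)(n,x-\bar t)\ge\frac12(x+1)_+$, and so
\[
w(n,x-\bar t)\ge\delta\bigl(\tfrac12(x+1)_+-\tfrac14\bigr).
\]
Since $\av{\phi_{u_0}}=0$, we have $\av{(\phi_{u_0}+1)_+}\ge\max(1,\frac12\av{|\phi_{u_0}|})$. Therefore every configuration satisfies
\begin{equation}\label{eq_Z0}
Z_{u_0}\ge\frac\delta4e^{u_0}\max\Bigl(1,\frac12\av{|\phi_{u_0}|}\Bigr).
\end{equation}
The first inequality in \eqref{eq_two} now gives $\P(M_N\le t)\le\exp(-\delta e^{u_0}/4)$.
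\end{proof}

\subsection{The lower bound}
We first flatten the large scales and then push down the arcs on which the field is still too high. Let $n\in\N$, and put $k_j=\lceil(N-1)e^{j-n}\rceil$ for $0\le j\le n$ and $K=k_0$. We assume $K\ge K_0$, where $K_0$ is a large constant depending on $\beta$.

Realise $X_N$ as $\Phi_N^*$ by Theorem~\ref{thm_kn}. Let $\Q$ be the measure under which the $\alpha_k$ are still independent, but $\alpha_0,\dots,\alpha_{K-1}$ all have the $\P$-law of $\alpha_{K-1}$. The other coefficients keep their laws. Then
\begin{equation}\label{eq_QP}
\frac{d\Q}{d\P}=\prod_{l=1}^K\frac Kl\bigl(1-|\alpha_{l-1}|^2\bigr)^{\beta(K-l)/2}\le\frac{K^K}{K!}\le e^K.
\end{equation}
Rotating $z$ multiplies each $\alpha_k$ by a phase, so the law of $X_N$ under $\Q$ is rotation invariant. Let $I_a$, for $1\le a\le K$, be the closed arc of length $2\pi/K$ centred at $\theta_a=2\pi a/K$.

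\begin{lemma}\label{lem_arc}
For every $a$ and $y\ge0$ we have $\Q\bigl(\sup_{\theta\in I_a}\phi(e^{i\theta})>\mu(n)+y\bigr)\le Ce^{-y}$.
\end{lemma}

\begin{proof}
For $|\theta|\le\pi$ let
\[
W_j(\theta)=\sqrt\beta\,\Re\bigl(\sigma\log\Phi^*_{k_j}(e^{i\theta})\bigr),\quad d(\theta)=\log(1+K|\theta|),\quad W_j^*=\max_\theta\bigl(W_j(\theta)-d(\theta)\bigr).
\]
The last step of the recursion gives $\phi\le W_n+C$ on the unit circle. By rotation invariance it is enough to bound
\[
A=\sup_{y\ge0}\ \max_{0\le j\le n}\ e^y\,\Q(W_j^*>\mu(j)+y)
\]
by a constant. Note that $A$ is finite, since $W_j\le Ck_j$.

\textbf{1. Step}: peaks are not too narrow. We claim that
\begin{equation}\label{eq_width}
\operatorname{Leb}\{\theta\colon W_j(\theta)-d(\theta)\ge W_j^*-C\}\ge c/k_j.
\end{equation}
Let $\theta^*$ be a maximiser and $k=k_j\ge K$. For $|\zeta|<1$ we have $\partial_\theta\Im\log(1-\zeta e^{i\theta})\le\frac12$. So if $\sigma=\pm i$, the function $W_j-d$ decreases at rate at most $Ck$ as we move away from $\theta^*$ in one of the two directions. This proves \eqref{eq_width} in that case.

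Let $\sigma=1$ and $r=1-1/k$, and let $P_r$ be the Poisson kernel. For $|\zeta|\le1$ we have $r|1-\zeta|^2\le|1-r\zeta|^2$. Applying this to each factor of $\Phi_k^*$ gives $W_j(\theta^*)\le\av{P_r(\cdot-\theta^*)W_j}+C$. The function $d$ is subadditive on the circle and $\av{P_rd}\le C$. Hence the non-negative function $W_j^*+d-W_j$ has mean at most $C$ with respect to $P_r(\cdot-\theta^*)$. Markov's inequality and $P_r\le Ck$ give \eqref{eq_width}.

\textbf{2. Step}: the field at one point. Fix $\theta$. Given the earlier coefficients, $\alpha_kz\Phi_k/\Phi_k^*$ at $z=e^{i\theta}$ has the law of $\alpha_k$. So $(W_j(\theta))_{0\le j\le n}$ has independent increments, where we count $W_0(\theta)$ as increment number $0$. By \eqref{eq_mgf}, the logarithmic Laplace transform of increment number $j$ is $\lambda^2/2+O(e^{-j}/K)$ for complex $|\lambda|\le4$.

Fix $m\le n$, let $V_j=\sqrt2j-W_j(\theta)$, and let $\tilde\Q$ have density proportional to $e^{\sqrt2W_m(\theta)}$ with respect to $\Q$. For every event $E$,
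\begin{equation}\label{eq_tilt}
\Q(E)\le Ce^{-m}\,\E_{\tilde\Q}[e^{\sqrt2V_m};E].
\end{equation}
Under $\tilde\Q$, the $j$-th increment of $V$ has mean $O(e^{-j})$ and variance $1+O(1/K)$, by Cauchy's estimates. Its exponential moments of order $\pm1$ are bounded. Thus $(V_j)_{j\le m}$ differs by a bounded deterministic sequence from a walk as in Lemma~\ref{lem_ballot}.

\textbf{3. Step}: first moment with a barrier. Let $y\ge3$ and
\[
\mathcal B=\bigl\{W_j^*\le\mu(j)+2y+2\log(1+\min(j,m-j))\text{ for all }0\le j\le m\bigr\}.
\]
A union bound gives $\Q(\mathcal B^c)\le4Ae^{-2y}$. Let $E_\theta$ be the event that $\mathcal B$ occurs and $W_m(\theta)\ge\mu(m)+y+d(\theta)-C$, with $C$ from \eqref{eq_width}. Then
\begin{equation}\label{eq_first}
\Q\bigl(\mathcal B,\,W_m^*>\mu(m)+y\bigr)\le Ck_m\int_{-\pi}^\pi\Q(E_\theta)\,d\theta.
\end{equation}
Write $d=d(\theta)$. On $E_\theta$ we have
\begin{align*}
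V_j&\ge-2y-d-2\log(1+j)&&\text{for }j\le m/3,\\
V_j-V_m&\ge-y-C-2\log(1+m-j)&&\text{for }j\ge2m/3,\\
V_m-\tfrac3{2\sqrt2}\log(1+m)&\in[-2y-d,\,-y-d+C].
\end{align*}
Apply the first bound of Lemma~\ref{lem_ballot} to the first third of the increments, and to the last third in reverse order and with opposite sign. Given these increments, apply the second bound to the middle third. This yields
\[
\tilde\Q(E_\theta)\le C(y+d)\,y^2(1+m)^{-3/2},
\]
which is trivially true for $m\le2$. By \eqref{eq_tilt}, $\Q(E_\theta)\le Ce^{-m}y^3(1+d)e^{-\sqrt2(y+d)}$. Since $\int(1+d)e^{-\sqrt2d}\,d\theta\le C/K$ and $k_m\le CKe^m$, the right hand side of \eqref{eq_first} is at most $Cy^3e^{-\sqrt2y}$. Therefore
\[
e^y\,\Q(W_m^*>\mu(m)+y)\le C+4Ae^{-y}\le C+A/2.
\]
For $y\le3$ the left hand side is at most $e^3$. It follows that $A\le C$.
\end{proof}

\begin{lemma}\label{lem_transport}
Let $K\le N/(\log N)^5$. Let $h_1,\dots,h_K\in\N_0$ satisfy $\sum_ah_a^2\le C_4K$ and $\max_ah_a\le C_4\log N$. Let $\mathcal A$ be the event that
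\[
\sup_{\theta\in I_a}\phi(e^{i\theta})\le\mu(n)+h_a\ \text{ for all }a\qquad\text{and}\qquad\sup_{|z|=1}|\Im\log X_N(z)|\le C_4\log N.
\]
Then, with constants that also depend on $C_4$,
\[
\P\bigl(\sqrt\beta M_N\le\mu(n)+C\bigr)\ge e^{-CK}\,\P(\mathcal A)^2.
\]
\end{lemma}

\begin{proof}
The derivative of $\frac1\pi\Im\log X_N(e^{i\theta})$ is the measure $\frac N{2\pi}d\theta-\sum_j\delta_{\omega_j}$. Let $G$ be a trigonometric polynomial of degree at most $2K$. Integration by parts and Bernstein's inequality $\av{|G'|}\le2K\av{|G|}$ show that on $\mathcal A$,
\begin{equation}\label{eq_koksma}
\Bigl|\sum_jG(\omega_j)-N\av G\Bigr|\le CK\log N\,\av{|G|}.
\end{equation}
In particular, $\sum_jG(\omega_j)\le CN\av G$ if $G\ge0$.

\textbf{1. Step}: the transport. The Fej\'er kernel $F_K(\theta)=\bigl(\frac{\sin(K\theta/2)}{K\sin(\theta/2)}\bigr)^2$ has degree $K-1$ and mean $1/K$. It is at least $4/\pi^2$ for $|\theta|\le\pi/K$, and $\sum_aF_K(\cdot-\theta_a)=1$. Hence $f=3\sum_ah_aF_K(\cdot-\theta_a)$ satisfies
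\[
f\ge h_a\text{ on }I_a,\qquad\|f\|\le C,\qquad0\le f\le C\log N.
\]
Let $\gamma$ be the real trigonometric polynomial with Fourier coefficients $\hat\gamma_0=0$ and $\hat\gamma_k=2i\bar\sigma\hat f_k/(\sqrt\beta N)$ for $k>0$. Then $\|\gamma\|\le C/N$. The bound $C\log(K+1)$ on the $L^1$ norm of the one-sided Dirichlet kernel and Bernstein's inequality give
\[
\|\gamma\|_\infty\le C(\log N)^2/N,\qquad\|\gamma'\|_\infty\le K\|\gamma\|_\infty\le C(\log N)^{-3}.
\]
So $T_\pm(\theta)=\theta\pm\gamma(\theta)$ are diffeomorphisms of the circle. Define
\[
p(\theta,\omega)=i\,\frac{\gamma(\theta)-\gamma(\omega)}{1-e^{i(\omega-\theta)}}.
\]
This is a trigonometric polynomial of degree at most $K$ in each variable. It satisfies $|p(\theta,\theta)|=|\gamma'(\theta)|$ and $|p|\le C\|\gamma\|_\infty\min(K,|\theta-\omega|^{-1})$, where $|\theta-\omega|$ is the distance on the circle. A Taylor expansion gives
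\begin{equation}\label{eq_taylor}
\log\bigl(1-e^{i(T_\pm\theta-T_\pm\omega)}\bigr)-\log\bigl(1-e^{i(\theta-\omega)}\bigr)=\pm p(\theta,\omega)+O\bigl(|p(\theta,\omega)|^2\bigr).
\end{equation}
Computing with Fourier series, we find
\begin{equation}\label{eq_fourier}
\av{p(\theta,\cdot)}=i\sum_{k>0}\hat\gamma_ke^{ik\theta},\qquad\iint|p|^2\frac{d\theta\,d\omega}{4\pi^2}=\sum_k|k||\hat\gamma_k|^2\le\frac{CK}{N^2}.
\end{equation}

\textbf{2. Step}: the effect on the field. Take a configuration in $\mathcal A$, and let $\phi^+$ be the field of the points $T_+\omega_j$. We have $\av{|p(\theta,\cdot)|}\le C\|\gamma\|_\infty\log N$ and $\av{|p(\theta,\cdot)|^2}\le CK\|\gamma\|_\infty^2$. Sum \eqref{eq_taylor} over $\omega=\omega_j$ and use \eqref{eq_koksma} and \eqref{eq_fourier}. This gives
\begin{align*}
\phi^+(e^{iT_+\theta})-\phi(e^{i\theta})&=\sqrt\beta N\Re\bigl(\sigma\av{p(\theta,\cdot)}\bigr)+O\Bigl(\frac KN(\log N)^4\Bigr)\\
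&=-f(\theta)+\av f+O(1/\log N).
\end{align*}
Hence $\phi^+\le\mu(n)+C$ on the unit circle. In other words, the image $T_+\mathcal A$ is contained in $\{\sqrt\beta M_N\le\mu(n)+C\}$.

\textbf{3. Step}: the effect on the probability. Let
\[
J_\pm=\prod_{j<k}\Bigl|\frac{e^{iT_\pm\omega_j}-e^{iT_\pm\omega_k}}{e^{i\omega_j}-e^{i\omega_k}}\Bigr|^\beta\prod_jT_\pm'(\omega_j).
\]
A change of variables gives $\P(T_+\mathcal A)=\E[J_+;\mathcal A]$ and $\E[J_-]=1$. By \eqref{eq_taylor}, the terms linear in $\gamma$ cancel in $\log J_++\log J_-$. On $\mathcal A$ we apply \eqref{eq_koksma} in both variables and then \eqref{eq_fourier}, and obtain
\[
\log J_++\log J_-\ge-C\sum_{j,k}|p(\omega_j,\omega_k)|^2\ge-CK.
\]
By Cauchy--Schwarz,
\[
\P(\mathcal A)^2\le\E[J_+;\mathcal A]\,\E[J_+^{-1};\mathcal A]\le\P(T_+\mathcal A)\,e^{CK}\,\E[J_-]=e^{CK}\,\P(T_+\mathcal A).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}(b)]
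Suppose that $K_0\le K\le N/(\log N)^5$. Let $h_a$ be the smallest non-negative integer with $\phi\le\mu(n)+h_a$ on $I_a$. We apply Lemma~\ref{lem_arc} to the given $\sigma$ and also to $i$ and $-i$. By Markov's inequality and a union bound, there is a constant $C_4$ such that with $\Q$-probability at least $\frac12$,
\[
\sum_ah_a^2\le C_4K,\qquad\max_ah_a\le C_4\log N,\qquad\sup_{|z|=1}|\Im\log X_N(z)|\le C_4\log N.
\]
At most $e^{CK}$ vectors in $\N_0^K$ satisfy the first inequality. For one of them, the event $\mathcal A$ of Lemma~\ref{lem_transport} therefore has $\Q(\mathcal A)\ge e^{-CK}$. By \eqref{eq_QP} also $\P(\mathcal A)\ge e^{-CK}$, and the lemma gives a constant $C_5$ with
\[
\P\bigl(\sqrt\beta M_N\le\mu(n)+C_5\bigr)\ge e^{-CK}.
\]
Given $t$, let $n$ be the largest integer with $\mu(n)+C_5\le\sqrt\beta\,t$. Then $K\asymp\kappa_N(t)$ by \eqref{eq_invert}. If $C\log\log N\le t\le m_N-C$ with $C$ large enough, then $n\ge1$ and $K_0\le K\le N/(\log N)^5$, as required.
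\end{proof}

\subsection{The conditioned field and the tails}

\begin{proof}[Proof of Theorem~\ref{thm_flat}]
Recall that $e^{u_0}\asymp\kappa_N(t)$. The second inequality in \eqref{eq_two} and \eqref{eq_Z0} give
\[
\P\bigl(\av{|\phi_{u_0}|}>y,\ M_N\le t\bigr)\le\exp\bigl((C_1-\delta y/8)e^{u_0}\bigr).
\]
Divide by the bound of Theorem~\ref{thm_main}(b). For $y\ge C$ the quotient is at most $\exp(-cy\kappa_N(t))$. Since $|\phi|$ is subharmonic, its circle averages increase with the radius. So the same bound holds for all $r\le r_{u_0}$, and $r_{u_0}\ge1-e^{-u_0}\ge1-C/\kappa_N(t)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Part (a) is Theorem~\ref{thm_main} with $t=x\sqrt{2/\beta}\log N$. Part (b) follows from Theorem~\ref{thm_main} and \eqref{eq_kappa} if $y\le m_N-1$. For $m_N-1<y\le m_N$ use the bound at $t=1$, and for $y>m_N$ use $M_N\ge0$.

For (c) it remains to bound the right tail. Choose $n$ with $K_0\le K\le3K_0$, so that $\mu(n)=\sqrt\beta\,m_N+O(1)$. Lemma~\ref{lem_arc} gives $\Q(M_N>m_N+y)\le Ce^{-cy}$. As $K$ is bounded, the product in \eqref{eq_QP} shows that $d\P/d\Q$ is bounded in $L^{1+\varepsilon}(\Q)$ for some $\varepsilon>0$. By H\"older's inequality, the same tail bound holds under $\P$ with a smaller $c$.
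\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ABB} L.-P.~Arguin, D.~Belius and P.~Bourgade, Maximum of the characteristic polynomial of random unitary matrices, \emph{Comm. Math. Phys.} 349 (2017).
\bibitem{BOW} N.~Barashkov, J.~Oikarinen and M.~D.~Wong, Small deviations of Gaussian multiplicative chaos and the free energy of the two-dimensional massless Sinh--Gordon model, arXiv:2408.16574.
\bibitem{BMP} P.~Bourgade, K.~Mody and M.~Pain, Optimal local law and central limit theorem for $\beta$-ensembles, \emph{Comm. Math. Phys.} 390 (2022).
\bibitem{B} M.~Bramson, Maximal displacement of branching Brownian motion, \emph{Comm. Pure Appl. Math.} 31 (1978).
\bibitem{CH} X.~Chen and H.~He, Lower deviation and moderate deviation probabilities for maximum of a branching random walk, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 56 (2020).
\bibitem{CMN} R.~Chhaibi, T.~Madaule and J.~Najnudel, On the maximum of the C$\beta$E field, \emph{Duke Math. J.} 167 (2018).
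\bibitem{DS17} B.~Derrida and Z.~Shi, Slower deviations of the branching Brownian motion and of branching random walks, \emph{J. Phys. A} 50 (2017).
\bibitem{DSp} B.~Derrida and H.~Spohn, Polymers on disordered trees, spin glasses, and traveling waves, \emph{J. Stat. Phys.} 51 (1988).
\bibitem{D} J.~Ding, Exponential and double exponential tails for maximum of two-dimensional discrete Gaussian free field, \emph{Probab. Theory Related Fields} 157 (2013).
\bibitem{FGH} D.~Farmer, S.~Gonek and C.~Hughes, The maximum size of $L$-functions, \emph{J. Reine Angew. Math.} 609 (2007).
\bibitem{FHL} M.~Fels, L.~Hartung and O.~Louidor, Gaussian free field on the tree subject to a hard wall I: Bounds, arXiv:2409.00541.
\bibitem{FHK} Y.~Fyodorov, G.~Hiary and J.~Keating, Freezing transition, characteristic polynomials of random matrices, and the Riemann zeta function, \emph{Phys. Rev. Lett.} 108 (2012).
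\bibitem{GH} N.~Gantert and T.~H\"ofelsauer, Large deviations for the maximum of a branching random walk, \emph{Electron. Commun. Probab.} 23 (2018), no.~34.
\bibitem{J} K.~Johansson, On Szeg\H{o}'s asymptotic formula for Toeplitz determinants and generalizations, \emph{Bull. Sci. Math.} 112 (1988).
\bibitem{K} J.-P.~Kahane, Sur le chaos multiplicatif, \emph{Ann. Sci. Math. Qu\'ebec} 9 (1985).
\bibitem{KN} R.~Killip and I.~Nenciu, Matrix models for circular ensembles, \emph{Int. Math. Res. Not.} (2004).
\bibitem{KS} R.~Killip and M.~Stoiciu, Eigenvalue statistics for CMV matrices: from Poisson to clock via random matrix ensembles, \emph{Duke Math. J.} 146 (2009).
\bibitem{LRV} H.~Lacoin, R.~Rhodes and V.~Vargas, Path integral for quantum Mabuchi K-energy, \emph{Duke Math. J.} 171 (2022).
\bibitem{L} G.~Lambert, Mesoscopic central limit theorem for the circular $\beta$-ensembles and applications, \emph{Electron. J. Probab.} 26 (2021).
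\bibitem{LNPZ} G.~Lambert, J.~Najnudel, E.~Paquette and O.~Zeitouni, The mass of the critical C$\beta$E chaos, arXiv:2611.38764.
\bibitem{McK} H.~P.~McKean, Application of Brownian motion to the equation of Kolmogorov--Petrovskii--Piskunov, \emph{Comm. Pure Appl. Math.} 28 (1975).
\bibitem{PZ18} E.~Paquette and O.~Zeitouni, The maximum of the CUE field, \emph{Int. Math. Res. Not.} (2018).
\bibitem{PZ25} E.~Paquette and O.~Zeitouni, The extremal landscape for the C$\beta$E ensemble, \emph{Forum Math. Pi} 13 (2025).
\bibitem{Pf} C.-E.~Pfister, On the symmetry of the Gibbs states in two dimensional lattice systems, \emph{Comm. Math. Phys.} 79 (1981).
\bibitem{Po} J.~Polchinski, Renormalization and effective Lagrangians, \emph{Nuclear Phys. B} 231 (1984).
\end{thebibliography}

\end{document}
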